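\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\KC}{\mathrm{KC}}
\newcommand{\KH}{\mathrm{KH}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\RG}{\mathbf R\Gamma}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[On the Kato--Kuzumaki Conjecture]{On the Kato--Kuzumaki Conjecture for Function Fields over Finite and Local Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

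\begin{abstract}
Let $k$ be a finite or non-archimedean local field of residue characteristic $p$, and $F$ a finitely generated extension of $k$, of cohomological dimension $c$ away from $p$. We show that, after inverting $p$, the Euler characteristic of any coherent sheaf on a proper $F$-scheme $Y$ annihilates the quotient of $K^M_{c-1}(F)$ by the norms from the closed points of $Y$. In particular, $F$ has the property $C_1^{c-1}$ away from $p$. This extends the prime-to-$p$ part of results of Wittenberg \cite{Wit} and of Izquierdo and Lucchini Arteche \cite{ILA} to every transcendence degree. When $k$ is finite we obtain, away from $p$, all the properties $C_i^q$ with $i+q\geq c$. It follows that the conjecture of Kato and Kuzumaki \cite{KK} holds for the perfect closure of every finitely generated field of positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the conjecture of Kato and Kuzumaki \cite{KK}, which describes the dimension of a field in Diophantine terms. For a scheme $Y$ of finite type over a field $F$, let $N_q(Y/F)\subseteq K_q^M(F)$ be the subgroup generated by the norms from the finite extensions $E/F$ with $Y(E)\neq\emptyset$, and put
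\[ A_q(Y/F)=K_q^M(F)/N_q(Y/F). \]
The field $F$ is $C_i^q$ if $A_q(Y/F')=0$ for every finite extension $F'/F$ and every hypersurface $Y\subset\PP^n_{F'}$ of degree $e$ with $e^i\leq n$. It is $C_i^q$ \emph{away from $p$} if these groups vanish after inverting $p$. The conjecture says that a perfect field is $C_i^q$ if and only if its cohomological dimension is at most $i+q$. (For imperfect fields the dimension is modified at the characteristic.) It fails for some very large fields constructed for the purpose \cite{Mer,CTM}, and the open problem is to decide it for the fields of arithmetic and geometry. Izquierdo \cite{Izq} proved it for function fields over $\mathbb C$.

We give a criterion for the vanishing of $A_q(Y/F)$ (see Theorem \ref{thm.criterion}) and verify it for function fields over local fields (see Theorem \ref{thm.local}). The last section contains the following applications. Here $F$ is finitely generated of transcendence degree $d$ over a finite or local field $k$ of residue characteristic $p$, and $c=d+1$ or $c=d+2$ respectively.
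\begin{enumerate}
\item For every coherent sheaf $\mathcal E$ on a proper $F$-scheme $Y$, the integer $\chi(Y,\mathcal E)$ annihilates $A_{c-1}(Y/F)[1/p]$ (see Theorem \ref{thm.strong}). Hence $F$ is $C_1^{c-1}$ away from $p$. Earlier results cover local fields \cite{Wit}, global function fields \cite{Izq} and, partially, function fields of $p$-adic curves \cite{ILA}.
\item The same group vanishes if $Y$ is smooth, projective and rationally chain connected, in any characteristic (see Theorem \ref{thm.strong}).
\item If $k$ is finite, then $F$ is $C_i^q$ away from $p$ exactly when $i+q\geq c$, and the perfect closure of $F$ satisfies the full conjecture (see Theorem \ref{thm.KK}).
\end{enumerate}
We do not treat the $p$-primary part for $F$ itself, nor the predicted properties with $i\geq2$ and $q<c-1$ when $k$ is local.

One step resembles Pelaez's proof that the slice filtration commutes with pullback \cite[Thm.~2.12, Prop.~3.3]{Pel}. He reduces the problem to the objects orthogonal to positive Tate twists, and controls these on a singular scheme by covering it with regular ones, by induction on the dimension. Here the obstruction is Kato homology, and the singular schemes are the fibre powers of a model of $Y$. A similar d\'evissage, with alterations in place of resolutions as in Kelly \cite{Kel}, shows that the obstruction is dual to the cohomology of Berkovich spaces (Proposition \ref{prop.comparison}). This theory is orthogonal to positive Tate twists (see the proof of Lemma \ref{lem.orthogonal}), and it commutes with pullback to every analytic point of the base. So the obstruction can be computed one fibre at a time. The new step is to kill it on each fibre with a point fixed by a Sylow subgroup of the Galois group.

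\subsection*{Notation}

We fix a prime $\ell$ and put $\Lambda=\Z/\ell$. We write $(-)^\vee$ for the $\Lambda$-linear dual and $M_{(\ell)}$ for $M\otimes\Z_{(\ell)}$. Complexes of $\Lambda$-modules are regarded as objects of the derived $\infty$-category. The \v Cech nerve of a map $Z'\to Z$ is denoted by $Z'_\bullet$, so $Z'_m$ is the fibre product over $Z$ of $m+1$ copies of $Z'$. If $F'/F$ is a field extension, $A_q(Y/F')$ means $A_q(Y_{F'}/F')$.

The standard rules for norms and residues in Milnor $K$-theory \cite[\S1]{Ros}, together with the valuative criterion of properness for (N3), give the following.
\begin{itemize}
\item[(N1)] The degree of any zero-cycle on $Y$ annihilates $A_q(Y/F)$. So this group has finite exponent if $Y\neq\emptyset$.
\item[(N2)] The subgroups $N_q$ are preserved by restriction along any extension $F'/F$, and by the norm if $F'/F$ is finite. In the finite case, $[F':F]$ annihilates the kernel of $A_q(Y/F)\to A_q(Y/F')$.
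\item[(N3)] If $Y$ is proper over $F$, the residue maps $N_{q+1}(Y/F(\!(t)\!))$ into $N_q(Y/F)$.
\end{itemize}

Let $L$ be a field complete for a nontrivial non-archimedean absolute value. We write $L^\circ$ for its valuation ring, $C$ for the completion of an algebraic closure $\bar L$, and $\Gamma$ for its absolute Galois group. For a quasi-projective $L$-scheme $Z$, let $|Z|$ be the topological space of its Berkovich analytification \cite{Ber}. It is locally compact and Hausdorff, and $|Z|=|Z_C|/\Gamma$. A projective map $Z'\to Z$ induces a proper map $|Z'|\to|Z|$. Its fibre over $x$ is $|Z'_x|$, where $Z'_x$ is the base change to the completed residue field $\mathcal H(x)$. Cohomology of these spaces means sheaf cohomology. We will need two further facts.
\begin{itemize}
\item[(B1)] Let $Z$ be projective. A \emph{model} of $Z$ is a flat projective $L^\circ$-scheme $\mathcal Z$ with generic fibre $Z$; its special fibre is denoted by $\mathcal Z_s$. The blow-ups of one model in finitely generated open ideals are cofinal among all models. There is a natural continuous map $\varprojlim\mathcal Z_s\to|Z|$, and it induces a natural isomorphism $\RG(|Z|,\Lambda)\cong\colim\RG_{\rm Zar}(\mathcal Z_s,\Lambda)$. See \cite{vdPS}.
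\item[(B2)] Let $Y,Z$ be quasi-projective over $C$, and let $y\in|Y|$, $z\in|Z|$. The tensor norm on $\mathcal H(y)\widehat\otimes_C\mathcal H(z)$ is multiplicative, so it defines a point $y\otimes z\in|Y\times_CZ|$ above $y$ and $z$. The map $z\mapsto y\otimes z$ is continuous. See \cite[\S5.2]{Ber} and \cite[Cors.~3.7, 3.14]{Poi}. This product is associative, symmetric, natural in $Y$ and $Z$, and compatible with isometric automorphisms of $C$.
\end{itemize}

\section{A criterion for the surjectivity of norms}

In this section $F$ is a field containing a primitive $\ell$-th root of unity, which we use to omit Tate twists, and $c\geq1$ is an integer with $\mathrm{cd}_\ell(F)\leq c$. We show that the obstruction to the vanishing of $A_{c-1}(Y/F)_{(\ell)}$ lies in Kato homology.

\begin{defi}[\cite{Kat}]
Let $Z$ be a separated $F$-scheme of finite type. Its \emph{Kato complex} $\KC(Z/F)$, or simply $\KC(Z)$, has terms
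\[ \KC_a(Z)=\bigoplus_{z\in Z_{(a)}}H^{a+c}(\kappa(z),\Lambda), \]
where $Z_{(a)}$ is the set of points of dimension $a$. The differential is given by residues. The homology groups are denoted by $\KH_a(Z)$.
\end{defi}

This is a graded piece of a cycle complex in the sense of \cite[\S\S3--4]{Ros}. In particular it is covariant for proper maps, and $\KC(Z\setminus D)=\KC(Z)/\KC(D)$ for $D\subseteq Z$ closed.

Let $f\colon Z\to\Spec F$ be the structure map, and put $H_n(Z)=H^{-n}_{\text{\'et}}(Z,f^!\Lambda)$. The niveau spectral sequence
\[ E^1_{a,b}=\bigoplus_{z\in Z_{(a)}}H^{a-b}(\kappa(z),\Lambda)\Longrightarrow H_{a+b}(Z) \]
is covariant for proper maps. Its rows with $b<-c$ vanish, and the row $b=-c$ is $\KC(Z)$ up to signs \cite[\S1]{JSS}. We obtain a natural isomorphism $H_{-c}(Z)\cong\KH_0(Z)$ and a natural exact sequence
\begin{equation}\label{eq.low}
\bigoplus_{z\in Z_{(0)}}H^{c-1}(\kappa(z),\Lambda)\longrightarrow H_{1-c}(Z)\longrightarrow\KH_1(Z)\longrightarrow0.
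\end{equation}

\begin{lem}\label{lem.connected}
Let $Y$ be proper and geometrically connected over $F$. Then the push-forward $\KH_0(Y)\to H^c(F,\Lambda)$ is bijective, and $H_{1-c}(Y)\to H^{c-1}(F,\Lambda)$ is surjective.
\end{lem}
\begin{proof}
The complex $\mathbf Rf_*f^!\Lambda$ is dual to $\mathbf Rf_*\Lambda$. Hence the fibre of the trace $\mathbf Rf_*f^!\Lambda\to\Lambda$ lies in cohomological degrees $\leq-1$. Its Galois cohomology therefore vanishes in degrees $\geq c$.
\end{proof}

\begin{thm}\label{thm.criterion}
Let $Y$ be proper and geometrically connected over $F$, with \v Cech nerve $Y_\bullet$. If $\Tot\KC(Y_\bullet)\to\KC(\Spec F)$ is a quasi-isomorphism, then $A_{c-1}(Y/F)_{(\ell)}=0$.
\end{thm}
\begin{proof}
The spectral sequence of the double complex has $E^1_{m,a}=\KH_a(Y_m)$, and its abutment vanishes in positive degrees. By Lemma \ref{lem.connected}, the row $a=0$ comes from a constant simplicial group, so $E^2_{2,0}=0$. Thus $E^2_{0,1}=E^\infty_{0,1}=0$. In other words,
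\[ \delta=\mathrm{pr}_{1*}-\mathrm{pr}_{2*}\colon\KH_1(Y\times Y)\longrightarrow\KH_1(Y) \]
is surjective.

Let $\alpha\in H^{c-1}(F,\Lambda)$. By Lemma \ref{lem.connected} it is the push-forward of some $\beta\in H_{1-c}(Y)$. By the surjectivity of $\delta$ and \eqref{eq.low} for $Y\times Y$, there is $\gamma\in H_{1-c}(Y\times Y)$ such that
\[ \beta'=\beta-\mathrm{pr}_{1*}\gamma+\mathrm{pr}_{2*}\gamma \]
maps to zero in $\KH_1(Y)$. The push-forward of $\beta'$ is still $\alpha$. By \eqref{eq.low} for $Y$, it follows that $\alpha$ is a sum of corestrictions from closed points of $Y$.

The norm residue isomorphism \cite{Voe} now gives $A_{c-1}(Y/F)/\ell=0$. We conclude by (N1).
\end{proof}

\section{The case of function fields over a local field}

In this section $k$ is a non-archimedean local field with finite residue field $\kappa$ of characteristic $p\neq\ell$. We assume that $k$ contains the $\ell$-th roots of unity. Kato complexes are formed with $c=1$ over $\kappa$, with $c=2$ over $k$, and with $c=d+2$ over an extension of $k$ of transcendence degree $d$. The letters $L$, $C$, $\Gamma$ keep their meaning from the Introduction.

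\begin{defi}
A projective $L$-scheme $Y$ \emph{has an $\ell$-fixed point} if an $\ell$-Sylow subgroup of $\Gamma$ fixes a point of $|Y_C|$.
\end{defi}

A closed point of degree prime to $\ell$ gives an $\ell$-fixed point. The next result says that, for the cohomology of Berkovich spaces, an $\ell$-fixed point is as good as a rational point.

\begin{prop}\label{prop.descent}
Let $g\colon Z'\to Z$ be a projective map of quasi-projective $L$-schemes. Assume that $Z'_x$ has an $\ell$-fixed point for every $x\in|Z|$. Then
\[ \RG_c(|Z|,\Lambda)\longrightarrow\Tot\RG_c(|Z'_\bullet|,\Lambda) \]
is an isomorphism.
\end{prop}
\begin{proof}
The maps $g_m\colon|Z'_m|\to|Z|$ are proper, so it suffices to see that $\Lambda\to\Tot\mathbf Rg_{\bullet*}\Lambda$ is an isomorphism. All the complexes lie in nonnegative degrees, so $\Tot$ commutes with stalks and with $\RG_c$. By proper base change for locally compact spaces, we may assume that $Z=\Spec L$.

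Put $T_m=|(Z'_m)_C|$ for $m\geq0$, and let $T_{-1}$ be a point. We must show that $T_\bullet/\Gamma$ has the cohomology of a point. Let $G$ be an $\ell$-Sylow subgroup fixing $y\in T_0$. By (B2), the maps
\[ h\colon T_m\to T_{m+1},\qquad z\mapsto y\otimes z \]
are continuous and $G$-equivariant, and they satisfy $d_0h=\mathrm{id}$ and $d_{j+1}h=hd_j$. They therefore contract the augmented complexes $H^i(T_\bullet/G,\Lambda)$, for each $i$. So the simplicial space $T_\bullet/G$ has the cohomology of a point.

Let $\Gamma'\supseteq G$ be an open subgroup and $\pi\colon T_\bullet/\Gamma'\to T_\bullet/\Gamma$ the projection. It is proper with finite fibres, so $\pi_*$ is exact. Summation over $\Gamma/\Gamma'$ gives a map $\pi_*\Lambda\to\Lambda$. Its composite with $\Lambda\to\pi_*\Lambda$ is $[\Gamma:\Gamma']$, which is a unit in $\Lambda$. Thus $\pi^*$ is injective on cohomology. The compact space $T_m/G$ is the inverse limit of the $T_m/\Gamma'$, so the cohomology of $T_\bullet/\Gamma$ injects into that of $T_\bullet/G$.
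\end{proof}

\begin{defi}
A map $Z'\to Z$ of projective $k$-schemes is an \emph{$\ell'$-envelope} if for every $z\in Z$ the fibre $Z'_z$ has a closed point of degree prime to $\ell$ over $\kappa(z)$. A model is \emph{resolved} if it is regular and its reduced special fibre is a strict normal crossings divisor.
\end{defi}

\begin{lem}\label{lem.envelope}
If $Z'\to Z$ is an $\ell'$-envelope, then $\Tot\KC(Z'_\bullet)\to\KC(Z)$ is a quasi-isomorphism.
\end{lem}
\begin{proof}
Filter both sides by the dimension of the image of a point in $Z$. The map on graded pieces is a sum of shifts of the maps
\[ \Tot\KC((Z'_z)_\bullet/\kappa(z))\longrightarrow\KC(\Spec\kappa(z)),\qquad z\in Z. \]
Choose $E/\kappa(z)$ of degree prime to $\ell$ with $Z'_z(E)\neq\emptyset$. Over $E$ the \v Cech nerve has an extra degeneracy, so the corresponding map is a quasi-isomorphism. Pull-back and push-forward along $E/\kappa(z)$ commute with the face maps, and their composite is $[E:\kappa(z)]$ \cite[\S4]{Ros}. So our map is a retract of a quasi-isomorphism.
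\end{proof}

\begin{lem}\label{lem.resolve}
Let $\mathcal Z$ be a model of a projective $k$-scheme $Z$. There is a map $\mathcal Z'\to\mathcal Z$ from a resolved model whose generic fibre is an $\ell'$-envelope of $Z$.
\end{lem}
\begin{proof}
We may assume that $\mathcal Z$ is reduced, and we use induction on $\dim Z$. By Gabber's theorem \cite[Thm.~2.4]{IT}, each irreducible component of $\mathcal Z$ has a projective alteration of degree prime to $\ell$ which is regular and whose reduced special fibre has normal crossings. After further blow-ups it is resolved.

Over a dense open subset of $Z$ these alterations are finite flat of degree prime to $\ell$, so their fibres have the required closed points. Let $D$ be the complement of this open subset. We add a resolved model for the closure of $D$ in $\mathcal Z$, which exists by induction.
\end{proof}

For a model $\mathcal Z$ of $Z$, residues define, up to signs, a map of complexes $\partial\colon\KC(Z/k)\to\KC(\mathcal Z_s/\kappa)$. It is natural in $\mathcal Z$, and its cone is the Kato complex of the arithmetic scheme $\mathcal Z$ \cite[\S\S1--2]{JS}.

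\begin{thm}[Kerz--Saito]\label{thm.KS}
\leavevmode
\begin{enumerate}
\item If $W$ is smooth, projective and connected over $\kappa$, then $\KC(W)\to\KC(\Spec\kappa)=\Lambda$ is a quasi-isomorphism.
\item If $\mathcal Z$ is a regular model, then $\partial$ is a quasi-isomorphism.
\end{enumerate}
\end{thm}
\begin{proof}
This is the prime-to-$p$ part of Kato's conjectures, proved in \cite[Thm.~8.1]{KS}.
\end{proof}

Thus the Kato homology of a variety with a resolved model is the homology of the dual complex; compare \cite{JS}, and \cite{KeS} for singular varieties over finite fields. We need a functorial form of this fact for all projective $k$-schemes. We obtain it by passing from regular to singular schemes; compare \cite[Prop.~3.3]{Pel}.

\begin{prop}\label{prop.comparison}
There is an isomorphism $\theta\colon\RG(|Z|,\Lambda)\to\KC(Z)^\vee$ of functors on projective $k$-schemes.
\end{prop}
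\begin{proof}
Consider first the projective $\kappa$-schemes, with the topology of finite coverings by closed subschemes. Both $\RG_{\rm Zar}(-,\Lambda)$ and $\KC(-)^\vee$ satisfy descent for it. The first functor takes the value $\Lambda$ on irreducible schemes, so it is the sheafification of the constant presheaf $\Lambda$. Hence the duals of the push-forwards $\KC(W)\to\Lambda$ extend to a natural map
\[ \RG_{\rm Zar}(W,\Lambda)\longrightarrow\KC(W)^\vee. \]
By Theorem \ref{thm.KS}(1) it is an isomorphism for smooth $W$. By descent, it is also an isomorphism for the special fibre of a resolved model. Composing with $\partial^\vee$, we get maps
\[ \theta_{\mathcal Z}\colon\RG_{\rm Zar}(\mathcal Z_s,\Lambda)\longrightarrow\KC(Z)^\vee, \]
natural in the flat projective $k^\circ$-scheme $\mathcal Z$. By Theorem \ref{thm.KS}(2), $\theta_{\mathcal Z}$ is an isomorphism if $\mathcal Z$ is resolved.

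A map from $Z$ to the generic fibre of any model extends to some model of $Z$, namely the closure of the graph. So (B1) says that $\RG(|-|,\Lambda)$ is the left Kan extension of $\mathcal Z\mapsto\RG_{\rm Zar}(\mathcal Z_s,\Lambda)$ along the generic fibre functor. The maps $\theta_{\mathcal Z}$ therefore define a natural map $\theta$. Let $P(Z)$ be its cone. It has the following properties.
\begin{enumerate}
\item[(a)] $H^iP(Z)=0$ for $i<-1$.
\item[(b)] $P(Z)\cong\Tot P(Z'_\bullet)$ for every $\ell'$-envelope $Z'\to Z$. This follows from Lemma \ref{lem.envelope} and Proposition \ref{prop.descent}, since each $Z'_x$ has a closed point of degree prime to $\ell$.
\item[(c)] Every class in $H^iP(Z)$ vanishes on some $\ell'$-envelope. Indeed, the class comes from the cone of some $\theta_{\mathcal Z}$. For $\mathcal Z'\to\mathcal Z$ as in Lemma \ref{lem.resolve}, the cone of $\theta_{\mathcal Z'}$ is zero.
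\end{enumerate}
Assume that $H^jP=0$ on all projective $k$-schemes for $j<i$. By (b), the map $H^iP(Z)\to H^iP(Z')$ is injective for every $\ell'$-envelope. So $H^iP=0$ by (c). The induction starts by (a), and we conclude that $P=0$.
\end{proof}

\begin{thm}\label{thm.local}
Let $Z\to X$ be a map of projective $k$-schemes, where $X$ is integral of dimension $d$ with function field $F$. Assume that:
\begin{enumerate}
\item the generic fibre $Y$ is geometrically connected;
\item for some dense open $U\subseteq X$, the fibre $Z_x$ has an $\ell$-fixed point for every $x\in|U|$.
\end{enumerate}
Then $A_{d+1}(Y/F)_{(\ell)}=0$.
\end{thm}
\begin{proof}
Let $V\subseteq U$ be a dense open subset, and $Z_{V,\bullet}$ the \v Cech nerve of $Z_V\to V$. Apply Proposition \ref{prop.comparison} to the augmented \v Cech nerve of $Z\to X$ and to its restriction to $X\setminus V$, and take fibres. This identifies the dual of
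\begin{equation}\label{eq.V}
\Tot\KC(Z_{V,\bullet}/k)\longrightarrow\KC(V/k)
\end{equation}
with $\RG_c(|V|,\Lambda)\to\Tot\RG_c(|Z_{V,\bullet}|,\Lambda)$. By Proposition \ref{prop.descent}, \eqref{eq.V} is a quasi-isomorphism.

In the colimit over $V$, only the points above the generic point of $X$ remain. So the colimit of \eqref{eq.V} is $\Tot\KC(Y_\bullet/F)\to\KC(\Spec F)$, shifted by $d$. Now Theorem \ref{thm.criterion} applies.
\end{proof}

It remains to produce fixed points. The first method is an equivariant form of the d\'evissage of Euler characteristics used in \cite{ELW,Wit}.

\begin{prop}\label{prop.orbit}
Let $Y$ be a projective $L$-scheme with $\chi(Y,\OO_Y)\neq0$, and let $m$ be the largest power of $\ell$ dividing this number. Then an $\ell$-Sylow subgroup $G\subseteq\Gamma$ has an orbit in $|Y_C|$ whose cardinality divides $m$.
\end{prop}
\begin{proof}
Choose a model of $Y$ and extend scalars to $C^\circ$. A finitely generated open ideal on the resulting scheme is defined over a finite extension of $L$, because $\bar L$ is dense in $C$. The blow-up in the product of its conjugates is a model $\mathcal Y$ of $Y_C$ on which $\Gamma$ acts. By (B1), these models are cofinal.

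Fix such a model. By flatness, $\chi(\mathcal Y_s,\OO)=\chi(Y,\OO_Y)$. The group $G$ acts semilinearly on the scheme $\mathcal Y_s$. Every point, closed or not, has an open stabilizer, since $\mathcal Y$ and the closure of the point are defined over finite extensions. So the cardinality of each orbit is a power of $\ell$.

Suppose that all these cardinalities are divisible by $\ell m$. We claim that $\ell m$ then divides $\chi(\mathcal E)$ for every $G$-equivariant coherent sheaf $\mathcal E$ on $\mathcal Y_s$. We use noetherian induction on the support. Let $\eta_1,\dots,\eta_r$ be the orbit of a generic point of the support, and let $\mathcal E_j\subseteq\mathcal E$ be the subsheaf of sections supported on the closure of $\eta_j$. The map $\bigoplus_j\mathcal E_j\to\mathcal E$ is equivariant, and it is an isomorphism at each $\eta_j$. So its kernel and cokernel have smaller support. The sheaves $\mathcal E_j$ are conjugate, and therefore
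\[ \chi(\mathcal E)\equiv r\,\chi(\mathcal E_1)\equiv0\pmod{\ell m}. \]
This proves the claim, and for $\mathcal E=\OO$ it contradicts the choice of $m$.

Hence the set $\Phi(\mathcal Y)\subseteq\mathcal Y_s$ of points whose orbit has at most $m$ elements is not empty. A point lies in $\Phi(\mathcal Y)$ if and only if, among any $m+1$ elements of $G$, two agree on it. So $\Phi(\mathcal Y)$ is closed in the constructible topology, which is compact and Hausdorff. It follows that $\varprojlim\Phi(\mathcal Y)\neq\emptyset$.

A point of this limit has at most $m$ conjugates under $G$, and so does its image in $|Y_C|$. The number of these conjugates is a power of $\ell$, so it divides $m$.
\end{proof}

The second method rests on orthogonality with respect to the slice filtration, in the $S^1$-stable form of \cite[Def.~2.7]{Pel}.

\begin{lem}\label{lem.orthogonal}
Let $V$ be smooth and quasi-projective over $C$, and let $V'\subseteq V$ be open and dense. Then the maps $V\times\PP^1\to V$ and $V'\to V$ induce isomorphisms on $H^*(|-|,\Q)$.
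\end{lem}
\begin{proof}
Put $B(V)=\RG(|V|,\Q)$. The projective line and closed discs over a complete field are contractible \cite[Ch.~4]{Ber}. By proper base change, $B(V)\cong B(V\times\PP^1)$. Exhausting the affine line by discs, we also get $B(V)\cong B(V\times\mathbb A^1)$.

An \'etale map which is an isomorphism over a closed subscheme $D$ is a local homeomorphism along $|D|$ \cite[Thm.~3.4.1]{Ber2}. So $B$ satisfies Nisnevich excision. Thus $B$ is a motivic $S^1$-spectrum which is right orthogonal to all $\PP^1$-suspensions, and hence to the Thom spaces of vector bundles of positive rank.

By homotopy purity \cite[\S3, Thm.~2.23]{MV}, removing a smooth closed subscheme of positive codimension does not change $B$. Since $C$ is perfect, $V'$ is obtained from $V$ by finitely many such steps.
\end{proof}

We call a smooth projective variety $Y$ over a field \emph{$\CH_0$-trivial} if $\CH_0(Y_\Omega)\otimes\Q\cong\Q$ for every algebraically closed extension $\Omega$. Such a variety is geometrically connected. Rationally chain connected varieties are examples.

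\begin{prop}\label{prop.chow}
A $\CH_0$-trivial variety $Y$ over $L$ has an $\ell$-fixed point.
\end{prop}
\begin{proof}
Put $T=|Y_C|$. This space is connected. We first show that every $a\in H^i(T,\Q)$ with $i>0$ is zero, following Mumford \cite{Mum}. We use that $|-|$ commutes with quotients by finite groups and turns finite universal homeomorphisms into homeomorphisms. In particular, for each $r$ the class $\sum_j\mathrm{pr}_j^*a$ on $|Y_C^r|$ descends to a class $a_r$ on $|\mathrm{Sym}^rY_C|$.

Let $\Omega$ be an algebraic closure of the function field of $Y_C$. Let $\eta\in Y(\Omega)$ be the generic point, and choose $y\in Y(C)$. For some $N>0$ the cycles $N\eta$ and $Ny$ are rationally equivalent. So there are an effective zero-cycle $z$ and a map $\PP^1_\Omega\to\mathrm{Sym}^rY_\Omega$ sending $0$ to $N\eta+z$ and $\infty$ to $Ny+z$ \cite[Ex.~1.6.3]{Ful}.

This map and the points of $z$ spread out over the normalization $W$ of a dense open $V\subseteq Y_C$ in a finite normal extension. Shrinking $V$, we may assume that $W$ is smooth. Let $\pi\colon W\to Y_C$ be the projection. Pull $a_r$ back to $|W\times\PP^1|$ and restrict it to $0$ and $\infty$. The two restrictions agree by Lemma \ref{lem.orthogonal}, which gives $N\pi^*a=0$. Since $|V|$ is the quotient of $|W|$ by a finite group, $a$ vanishes on $|V|$. So $a=0$, again by Lemma \ref{lem.orthogonal}. Thus $T$ has Euler characteristic $1$.

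Now suppose that an $\ell$-Sylow subgroup $G$ has no fixed point on $T$. The stabilizer of each $t\in T$ lies in an open normal subgroup $G_t$ of index $\ell$. As $T/G_t$ is Hausdorff, $t$ has a $G_t$-stable open neighbourhood whose $\ell$ translates are disjoint. Choose inside it a compact semi-algebraic neighbourhood of $t$ defined over $\bar L$. This set has finitely many translates under $G$; let $T_t$ be their union. Then $T_t$ admits a continuous equivariant map to $G/G_t$.

Finitely many of the $T_t$ cover $T$. Each intersection of members of this covering is compact and semi-algebraic, so it has the homotopy type of a finite complex \cite[Thm.~14.2.1]{HL}. It is also a disjoint union of $\ell$ homeomorphic open subsets, so its Euler characteristic is divisible by $\ell$. By Mayer--Vietoris the same is true of $T$, a contradiction.
\end{proof}

\section{Applications}

In this section $k$ is a finite field of characteristic $p$, or a non-archimedean local field with finite residue field of characteristic $p$. The field $F$ is finitely generated of transcendence degree $d$ over $k$. We put $c=d+1$ if $k$ is finite and $c=d+2$ if $k$ is local.

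Part (1) of the next theorem is the strong $C_1^{c-1}$ property away from $p$, in the terminology of \cite{Wit}.

\begin{thm}\label{thm.strong}
Let $Y$ be a proper $F$-scheme.
\begin{enumerate}
\item For every coherent sheaf $\mathcal E$ on $Y$, the integer $\chi(Y,\mathcal E)$ annihilates $A_{c-1}(Y/F)[1/p]$.
\item If $Y$ is smooth, projective and $\CH_0$-trivial, then $A_{c-1}(Y/F)[1/p]=0$.
\end{enumerate}
\end{thm}
\begin{proof}
We may assume that $Y\neq\emptyset$. Suppose first that $k$ is local, and put $q=d+1$. By (N1) it suffices to treat $A_q(Y/F)_{(\ell)}$ for each prime $\ell\neq p$. By (N2) we may assume that $k$ contains the $\ell$-th roots of unity.

(1): By Chow's lemma and induction on supports, the Grothendieck group of coherent sheaves on $Y$ is generated by the classes of $\mathbf Rg_*\OO_{Y'}$, for maps $g\colon Y'\to Y$ with $Y'$ integral and projective. The group $A_q(Y/F)$ is a quotient of $A_q(Y'/F)$. So we may assume that $Y$ is integral and projective and that $\mathcal E=\OO_Y$.

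Let $F'=H^0(Y,\OO_Y)$. The Euler characteristic over $F$ is $[F':F]$ times the Euler characteristic over $F'$. By restriction and norm, the assertion for the $F'$-scheme $Y$ implies the assertion over $F$. So we may also assume that $Y$ is geometrically connected. There is nothing to prove if $\chi(Y,\OO_Y)=0$. Otherwise, let $m$ be the largest power of $\ell$ dividing it.

Extend $Y\to\Spec F$ to a map $Z\to X$ of integral projective $k$-schemes. It is flat over a dense open $U\subseteq X$. Let $S\to X$ be the quotient of the $m$-fold fibre power of $Z\to X$ by the symmetric group. Its generic fibre $S_F=\mathrm{Sym}^mY$ is geometrically connected.

Let $x\in|U|$, and take $L=\mathcal H(x)$. Then $\chi(Z_x,\OO)=\chi(Y,\OO_Y)$. By Proposition \ref{prop.orbit}, an $\ell$-Sylow subgroup $G$ has an orbit in $|(Z_x)_C|$ whose cardinality divides $m$. List its elements as $y_1,\dots,y_m$, each repeated equally often. By (B2), every element of $G$ moves the point $y_1\otimes\dots\otimes y_m$ as some permutation of the factors does. So its image is an $\ell$-fixed point of $S_x$. Theorem \ref{thm.local} now gives $A_q(S_F/F)_{(\ell)}=0$.

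Let $E/F$ be finite with $S_F(E)\neq\emptyset$. Then $Y$ has a zero-cycle of degree $m$ over the perfect closure of $E$. Hence it has a zero-cycle over $E$ whose degree is $m$ times a power of $p$. By (N1) and (N2),
\[ m\,K^M_q(F)_{(\ell)}=m\,N_q(S_F/F)_{(\ell)}\subseteq N_q(Y/F)_{(\ell)}. \]

(2): Choose $Z\to X$ as above. A multiple of the diagonal of $Y$ decomposes as in \cite{BS}, and this decomposition spreads out. So the fibres over a dense open subset of $X$ are smooth and $\CH_0$-trivial. We conclude by Proposition \ref{prop.chow} and Theorem \ref{thm.local}.

Finally, suppose that $k$ is finite. Enlarging $k$, we may assume that it is algebraically closed in $F$. Let $F'\subseteq F(\!(t)\!)$ be the fraction field of $F\otimes_kk(\!(t)\!)$. It is finitely generated of transcendence degree $d$ over the local field $k(\!(t)\!)$. By (N2) and (N3), the residue induces a map $A_{d+1}(Y/F')\to A_d(Y/F)$. It sends $\{t\}\cdot\alpha$ to $\alpha$, so it is surjective. Both assertions follow from the local case.
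\end{proof}

\begin{cor}\label{cor.lowdegree}
Let $Y\subseteq\PP^n_F$ be defined by forms of positive degrees $e_1,\dots,e_r$ with $\sum e_j\leq n$. Then $A_{c-1}(Y/F)[1/p]=0$. In particular, $F$ is $C_1^{c-1}$ away from $p$.
\end{cor}
\begin{proof}
We have $\chi(\PP^n,\OO(-a))=0$ for $1\leq a\leq n$. So the Koszul complex of the forms has Euler characteristic $1$. Its homology sheaves are coherent $\OO_Y$-modules, and we apply Theorem \ref{thm.strong}(1) to each of them.
\end{proof}

For the remaining properties we pass to the subfield generated by the entries of a symbol, as Izquierdo does over $\mathbb C$ \cite{Izq}, and then use the counting argument of Tsen and Lang.

\begin{thm}\label{thm.KK}
Assume that $k$ is finite, and let $P$ be the perfect closure of $F$. For $i,q\geq0$, the following conditions are equivalent:
\begin{enumerate}
\item $i+q\geq d+1$;
\item $P$ is $C_i^q$;
\item $F$ is $C_i^q$ away from $p$.
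\end{enumerate}
Since $P$ has cohomological dimension $d+1$, it satisfies the conjecture of Kato and Kuzumaki.
\end{thm}
\begin{proof}
(1)$\Rightarrow$(2): The finite extensions of $P$ are fields of the same kind. So it suffices to consider a hypersurface $Y\subset\PP^n_P$, given by a form $f$ of degree $e$ with $e^i\leq n$.

If $q=0$, then $Y$ has a rational point by the theorems of Chevalley and Lang--Nagata \cite{Lan,Nag}. Let $q\geq1$. Then $A_q(Y/P)$ is $p$-divisible and has finite exponent, so it suffices to show that $A_q(Y/P)[1/p]=0$. For $q\geq d+1$ this follows from \cite{Voe}, because corestriction is surjective in degrees at least the cohomological dimension.

So let $1\leq q\leq d$, and let $\alpha\in K^M_q(P)$ be a symbol. Choose a subfield $P_0\subseteq P$ of transcendence degree $q$ over $k$ which contains the entries of $\alpha$ and is algebraically closed in $P$. Then $P_0$ is perfect, so $P\otimes_{P_0}E$ is a field for every finite extension $E/P_0$.

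The coefficients of $f$ generate over $P_0$ a finite extension of a rational function field $P_0(x_1,\dots,x_s)$, where $s\leq d-q\leq i-1$. Let $b_1,\dots,b_\delta$ be a basis of this extension. For $N\geq0$, substitute in $f(y_0,\dots,y_n)$ the expressions
\[ y_j=\sum_{a=1}^{\delta}\ \sum_{\nu\in\{0,\dots,N\}^s}u_{j,a,\nu}\,x^\nu b_a. \]
Expand in the basis, clear denominators, and collect the monomials in $x$. The equation $f=0$ becomes a system of at most $\delta(eN+N_0)^s$ forms of degree $e$ over $P_0$, in the $\delta(n+1)(N+1)^s$ unknowns $u_{j,a,\nu}$. Here $N_0$ does not depend on $N$. Since $e^{s+1}<n+1$, for large $N$ the sum of the degrees is less than the number of unknowns.

Let $Y_0$ be the projective $P_0$-scheme defined by this system. Both $Y_0$ and $\alpha$ are defined over a finitely generated subfield of $P_0$ of transcendence degree $q$. By Corollary \ref{cor.lowdegree} and (N2), a $p$-power multiple of $\alpha$ is a sum of norms from finite extensions $E/P_0$ with $Y_0(E)\neq\emptyset$. The elements $x^\nu b_a$ are linearly independent over $P_0$, so a point of $Y_0(E)$ gives a nontrivial zero of $f$ in the field $P\otimes_{P_0}E$. Norms commute with base change, so the same multiple of $\alpha$ lies in $N_q(Y/P)$.

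(2)$\Rightarrow$(3): This follows from (N2).

(3)$\Rightarrow$(1): This is the usual argument with norm forms. Suppose that $i+q\leq d$, and choose a prime $\ell\neq p$. Take a regular closed point on a variety with function field $F$, with residue field $\kappa$ and local parameters $t_1,\dots,t_d$. Then $F$ embeds in $H=\kappa(\!(t_1)\!)\cdots(\!(t_d)\!)$, which is henselian for its valuation $v$ of rank $d$.

Let $\psi\in H^1(H,\Lambda)$ be a nonzero character coming from $\kappa$. Let $\varphi$ be a lift to the local ring of the norm form of the extension of $\kappa$ of degree $\ell$. Consider the hypersurface $Y$ over $F$ given by
\[ \sum_{\nu\in\{0,\dots,\ell-1\}^i}t_1^{\nu_1}\cdots t_i^{\nu_i}\,\varphi(y_\nu)=0, \]
where each $y_\nu$ is a block of $\ell$ variables. It has degree $\ell$ and lies in $\PP^n$ with $n=\ell^{i+1}-1\geq\ell^i$.

Let $E/H$ be finite with $Y(E)\neq\emptyset$. We claim that $\beta=\psi\cup(t_1)\cup\dots\cup(t_i)$ vanishes over $E$. We may assume that $\psi_E\neq0$. Then the reduction of $\varphi$ is anisotropic over the residue field of $E$, so $v(\varphi(y))\in\ell\,v(E^\times)$ for $y\neq0$. Two nonzero terms of the equation must have the same valuation. So a monomial in $t_1,\dots,t_i$, with exponents not all divisible by $\ell$, is a unit times an $\ell$-th power. For every unit $u$ we have $\psi\cup(u)=0$, because the residue field is finite. Together with the relation $(t_j)\cup(t_j)=(-1)\cup(t_j)$, this proves the claim.

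By the projection formula, cup product with $\beta$ kills $N_q(Y/H)$. On the other hand, taking residues shows that $\beta\cup(t_{i+1})\cup\dots\cup(t_{i+q})\neq0$. By (N2), the symbol $\{t_{i+1},\dots,t_{i+q}\}$ is nonzero in $A_q(Y/F)/\ell$. So (3) fails.
\end{proof}

\begin{rmk}
For function fields over finite fields, the cases $q=0$ and $i=0$ of Theorem \ref{thm.KK} come from \cite{Lan,Nag} and from \cite{KK,Voe}, and the case $d=1$ is treated in \cite{Izq}. To our knowledge, for $d\geq2$ none of the properties $C_i^q$ with $i,q\geq1$ and $i+q=d+1$ was known, even away from $p$.

For the function field of a $p$-adic curve, Izquierdo and Lucchini Arteche \cite{ILA} prove $C_2^2$. They reach the predicted bound $e\leq n$ when the curve has a point over an unramified extension. Gambardella \cite{Gam} obtains analogous results for curves over higher local fields. Corollary \ref{cor.lowdegree} gives the predicted bound over local fields with no hypothesis on the curve, and in every dimension.

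The results of \cite{ILA} include the $p$-primary part, whereas ours do not, since Lemma \ref{lem.resolve} and Theorem \ref{thm.KS} require $\ell\neq p$. By (N1), this makes no difference for hypersurfaces of degree prime to $p$.
\end{rmk}

\end{document}
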